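# Fractal local smoothing for the wave equation: the sharp planar theorem and a counterexample

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the local smoothing estimate in 2+1 dimensions at the critical exponent $p=2+2\gamma$ for every set of times of Assouad dimension $\gamma$. This settles Wheeler's fractal local smoothing conjecture in the plane, and gives the sharp $L^p$ variation bounds for circular averages over such sets when their Minkowski and Assouad dimensions agree. We also show that the more general conjecture of Beltran, Roos, Rutar and Seeger is false in every dimension.

## 1. Introduction

Let $U(t)=e^{it\sqrt{-\Delta}}$ on $\mathbb R^d$, $d\ge2$. Let $\lambda=2^n$ and $P_n=\phi_0(|D|/\lambda)$, where $\phi_0\in C_c^\infty(0,\infty)$ equals 1 near 1. Write $N(E,\rho)$ for the $\rho$-covering number of $E$. Call $E$ a **$(C_0,\gamma)$-set** if
$$N(E\cap I,\rho)\le C_0(|I|/\rho)^\gamma\quad\text{for all intervals }I\text{ and }0<\rho\le |I|.$$
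The infimum of the admissible $\gamma$ is the Assouad dimension $\dim_AE$. The upper Minkowski dimension is $\dim_ME$.

For $E\subset[1,2]$ and $2\le p<\infty$, let $\kappa_E(p)$ be the infimum of all $\kappa$ such that
$$\sum_{t\in E_n}\|U(t)P_nf\|_p^p\lesssim\lambda^\kappa\|f\|_p^p$$
for all $n$ and all maximal $\lambda^{-1}$-separated sets $E_n\subset E$. Put $\alpha=(d-1)(\frac p2-1)$.

Wheeler [W] conjectured that $\kappa_E(p)=\beta$ at the critical exponent $\alpha=\beta$ when $\dim_ME=\dim_AE=\beta$. He also gave a version for Ahlfors regular measures, and proved variation bounds conditional on the conjecture. Beltran, Roos, Rutar and Seeger [BRRS] proved
$$\kappa_E(p)\ge\nu_E^\sharp(\alpha):=\limsup_{\delta\to0}\frac{\log\sup_{\delta\le|I|\le1}|I|^{-\alpha}N(E\cap I,\delta)}{\log(1/\delta)}\ \ge\ \max(\alpha,\dim_ME).$$
They conjectured that $\kappa_E(p)=\nu_E^\sharp(\alpha)$ for every $E$. This is also Problem 8.1 in [RS].

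**Previous results.**

- The conjectured bound holds for radial $f$ [BRRS].
- For $p\ge 2d/(d-1)$ it follows from Sogge's local smoothing conjecture. That conjecture was proved for $d=2$ by Guth, Wang and Zhang [GWZ], and OpenAI has announced a proof in all dimensions (see [Wa]). Interpolation with $L^2$ gives only $\kappa_E\le\beta+(1-\beta)\alpha$ for $\alpha\le1$, where $\beta=\dim_ME$.
- Sharp $L^p\to L^q$ bounds with $p<q$ appear in [W, BRRS, LRZZ]. For $(C_0,\gamma)$-sets and $d=2$, Lee, Roncal, Zhang and Zhao [LRZZ] reach $q>2+2\gamma+\frac{2\gamma}{1+2\gamma}$ on the critical line, and conjecture $q>2+2\gamma$. Related weighted decoupling inequalities are in [Sc].

To my knowledge, no sharp planar $L^p$ estimate with $2<p<4$ was known for any set with $0<\dim_AE<1$.

**Theorem 1.** *Let $d=2$, $0<\gamma\le1$, $p=2+2\gamma$ and $\epsilon>0$. For every $\lambda^{-1}$-separated $(C_0,\gamma)$-set $E\subset[0,3]$,*
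$$\sum_{t\in E}\|U(t)P_nf\|_p^p\le C(C_0,\gamma,\epsilon)\,\lambda^{\gamma+\epsilon}\|f\|_p^p .$$

**Corollary 2.** *Let $d=2$.*

(a) *If $\dim_ME=\beta$ and $\dim_AE=\gamma>0$, then $\kappa_E(p)\le\max\{\alpha,\ \beta+(1-\beta/\gamma)\alpha\}$. In particular $\kappa_E(p)=\max(\alpha,\beta)$ for all $p\ge 2$ when $\beta=\gamma$.*

(b) *If $\mu$ is an Ahlfors $\beta$-regular measure on $[1,2]$, $\beta>0$, then for $2\le p\le2+2\beta$,*
$$\int\|U(t)P_nf\|_p^p\,d\mu(t)\lesssim_\epsilon\lambda^\epsilon\|f\|_p^p.$$

These are Wheeler's two conjectures in the plane. He normalises the first by $\#E_n$ instead of $\lambda^\beta$. The two normalisations are equivalent if the Minkowski dimension exists as a limit, and otherwise only $\lambda^\beta$ is compatible with the fixed-time lower bound. Interpolating Theorem 1 with the $L^1\to L^\infty$ bound gives the full planar range conjectured in [LRZZ], up to a factor $\lambda^\epsilon$.

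The Assouad dimension cannot be replaced by the quasi-Assouad dimension, or by anything else that $\nu_E^\sharp$ records.

**Theorem 3.** *Let $0<\beta<\gamma\le1$. There is a compact $E\subset[1,2]$ with Hausdorff, Minkowski and quasi-Assouad dimension $\beta$, with $\dim_AE=\gamma$ and $\nu_E^\sharp(\alpha)=\max(\alpha,\beta)$, such that in every dimension $d\ge2$*
$$\kappa_E(p)\ge\beta+\tfrac14(1-\beta/\gamma)\alpha .$$
*Hence the conjecture of [BRRS] fails whenever $0<\alpha<4\beta\gamma/(3\gamma+\beta)$. This range includes the critical exponent $\alpha=\beta$.*

Finally, let $A_tf(x)$ be the average of $f$ over the circle of radius $t$ about $x$. Let $V^r_EAf(x)$ be the $r$-variation of $t\mapsto A_tf(x)$ on $E$.

**Theorem 4.** *Let $d=2$, $E\subset[1,2]$, $\dim_ME=\dim_AE=\beta>0$, $1\le p<\infty$ and $1\le r\le\infty$. Then $V^r_EA$ is bounded on $L^p$ if*
$$p>1+\beta,\qquad \frac\beta r<\min\Big\{1-\frac1p,\ \frac12,\ \frac{1+\beta}p\Big\}.$$
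*The corresponding non-strict inequalities are necessary.*

For $E=[1,2]$ see [JSW, BORSS]. The analogue of Theorem 1 for $d\ge3$ is not proved here.

**Method.** We follow the energy of the wave through a two-parameter family of phase-space cells, with entropy as bookkeeping. Two telescoping sums show that in almost every short range of scales, time, direction and position are nearly independent. The distribution of positions is then nearly invariant under translation by a time multiplied by a difference of velocities. The Assouad condition forces such a distribution to be large.

The cells, and the reduction to a short cone, come from [GWZ], but we do not use their estimates. Extracting product structure from scale invariance is an idea of Orponen and Shmerkin [OS1]. Multi-parameter Lipschitz branching functions appear in [CPZ]. Lemma 5 is a form of the flattening principle of Hochman [H] and Shmerkin [Sh], and we prove it directly. A related phenomenon, Marstrand's theorem for uniformly perfect measures of directions, was recently found in [OS2, CSWZ].

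Logarithms are to base 2. We write $H$ for Shannon entropy and $I(\cdot\,;\cdot)$ for mutual information. We often use Gibbs' inequality:
$$H(W)+\mathbb E\log w(W)\le\log\sum_x w(x)\qquad(w\ge0).$$

## 2. Two single-scale lemmas

**Lemma 5.** *Let $\epsilon>0$, $\Lambda\ge1$ and $0<\theta\le1$. Let $\nu$ be a measure of mass at most 1 on a finite $(C_0,\gamma)$-set in $[0,1)$, with $\nu(I)\le\mathsf m$ whenever $|I|=1/\Lambda$. Then $\{|\xi|\le\Lambda:|\hat\nu(\xi)|\ge\theta\}$ meets at most*
$$C\theta^{-C}\Lambda^{1+\epsilon}\,\mathsf m^{1/\gamma}$$
*of the intervals $[i,i+1)$, $i\in\mathbb Z$. Here $C=C(C_0,\gamma,\epsilon)$.*

*Proof.* Assume $\epsilon$ is small. Let $\mathcal S$ contain one such $\xi$ from each of these intervals. For suitable unimodular $c_\xi$, the function $g(t)=|\mathcal S|^{-1}\sum_{\mathcal S}c_\xi e^{-it\xi}$ satisfies $\int\operatorname{Re}g\,d\nu\ge\theta$. So $X=\{t\in\operatorname{supp}\nu:\operatorname{Re}g(t)\ge\theta/2\}$ has mass at least $\theta/2$. By Jensen's inequality, every probability measure $\nu_0$ on $X$ satisfies
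$$|\mathcal S|(\theta/2)^{2k}\le\sum_{\mathcal S}|\hat\nu_0(\xi)|^{2k}\lesssim_k\Lambda\sup_{|I|=1/\Lambda}\nu_0^{*k}(I).\tag{1}$$
The second inequality is the Plancherel–Pólya inequality applied to $\nu_0^{*k}*\Lambda1_{[0,1/\Lambda]}$.

*Choice of $\nu_0$.* Let $B$ be a large integer, $K=\lceil1/\epsilon\rceil$ and $A=B^K$. Consider the tree of $B$-adic intervals of length at least $1/\Lambda$ that meet $X$. It has $\gtrsim_B\theta/\mathsf m$ leaves.

Prune it from the leaves upwards so that no two siblings are adjacent, and every vertex of level $l-1$ has the same number $R_l$ of children. By dyadic pigeonholing, each level costs a factor $O(\log B)\le B^\epsilon$. Thus $\prod R_l\gtrsim\Lambda^{-\epsilon}\theta/\mathsf m$.

Let $l_1$ be the first level with $R_l>1$, and let $l_{i+1}$ be the first such level with $l\ge l_i+K$. Suppose this gives $N$ levels; then $A^N\lesssim\Lambda$. A product of $K$ consecutive $R_l$ is at most $2C_0A^\gamma\le A^{\gamma+\epsilon}$. Therefore
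$$A^{\gamma N}\gtrsim\Lambda^{-2\epsilon}\theta/\mathsf m.\tag{2}$$

Keep two children at the levels $l_i$, one child at the other levels, and one point of $X$ in each remaining leaf. Let $\nu_0$ be uniform on these points. The martingale decomposition of a $\nu_0$-random point is
$$\text{const}+\sum_{i\le N}\varepsilon_id_i .$$
Here the $\varepsilon_i$ are independent signs, $d_i$ depends only on earlier signs, and $r_i/(2B)\le d_i\le r_i$ with $r_i=B^{1-l_i}$. Note that $Ar_i\le r_{i-1}$.

*Flattening.* Add $k=A^2$ independent copies, and let $S_i$ be the sum of their $i$-th terms. Condition on the earlier signs. By the Littlewood–Offord inequality of Erdős, $S_i$ lies in a given interval of length $r_i$ with probability $O(B/A)$. Also $S_i/(Ar_i)$ is subgaussian with an absolute constant.

Fix $x\in\mathbb R$, and put $\Phi_0=1$ and $\Phi_i=\exp(-|S_1+\dots+S_i-x|/r_i)$. Then
$$\Phi_i\le\Phi_{i-1}\cdot\Phi_i^{1/2}\exp\big(|S_i|/(Ar_i)\big).$$
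Hölder's inequality with exponents $1/(1-\epsilon)$ and $1/\epsilon$ gives, for large $B$,
$$\mathbb E[\Phi_i\mid\text{earlier signs}]\le C_\epsilon(B/A)^{1-\epsilon}\Phi_{i-1}\le A^{-1+3\epsilon}\Phi_{i-1}.$$
Since all $r_i\ge1/\Lambda$, the supremum in (1) is $O(A^{-N}\Lambda^{3\epsilon})$. Combine this with (2) and rename $\epsilon$. ∎

Let $\lfloor\cdot\rfloor_\delta$ denote rounding down to $\delta\mathbb Z$ in each coordinate. Given $\zeta$ and $\delta$, call a real random variable $W$ **$s$-spread** on a set of scales if there is a set $G$ with
$$\mathbb P(W\in G)\ge1-\zeta,\qquad\mathbb P(W\in G\cap I)\le\delta^{-\zeta}|I|^s$$
for all intervals $I$ whose length is one of those scales.

**Lemma 6.** *Given $C_0,\gamma$ and $0<\epsilon<1$, there is $\zeta>0$ such that the following holds for all small dyadic $\delta$.*

*Let $m\in\{1,2\}$. If $m=1$ let $w(v)=v$. If $m=2$ let $w(v)=(v,\phi(v))$, where $\phi'(0)=0$ and $C_0^{-1}\le|\phi''|\le C_0$ on $[0,1]$. Let $T,V\in[0,1)$ and $R\in(\delta\mathbb Z\cap[0,1))^m$ be finitely valued random variables, with $T$ in a $(C_0,\gamma)$-set. Put $Z=R+\lfloor Tw(V)\rfloor_\delta$. Assume that*
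$$I(V;T,Z)+I(T;V,R)\le\zeta^2|\log\delta|,\tag{3}$$
*and that $V$ is $b$-spread on $[\delta,1]$, where $\epsilon\le b\le1$.*

(i) *If $m=1$ and $T$ is $s$-spread on $\{\delta\}$, then $H(Z|T)\ge(s/\gamma-5\epsilon)|\log\delta|$.*

(ii) *If $m=2$, $T$ is $s$-spread on $[\delta,1]$ and $b+s/\gamma\ge1+\epsilon$, then $H(Z|T)\ge(2-5\epsilon)|\log\delta|$.*

*Proof.* By (3), $H(R|V)\le H(Z|T)+\zeta^2|\log\delta|$. So it suffices to bound $\mathsf h=H(R|V)+\epsilon|\log\delta|$ from below.

Let $\nu,\mu$ be the laws of $T,V$, and let $\nu',\mu'$ be their restrictions to the respective sets $G$. Let $\mathsf p_v$ be the law of $R$ given $V=v$, and $\mathsf q_t$ the law of $Z$ given $T=t$. Let $P$ be the law of $(T,V,R)$. The two terms in (3) are the expectations of
$$\log\frac{P(T,V,R)}{\nu(T)\mu(V)\mathsf q_T(Z)}\qquad\text{and}\qquad\log\frac{P(T,V,R)}{\nu(T)\mu(V)\mathsf p_V(R)}.$$
Their negative parts have expectation $O(1)$. Hence each exceeds $\zeta|\log\delta|$ with probability at most $2\zeta$. By Markov's inequality, $\mathsf p_V(R)\ge2^{-\mathsf h}$ with probability at least $\epsilon/3$.

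Put $g_v=\sqrt{\mathsf p_v}\,1_{\{\mathsf p_v\ge2^{-\mathsf h}\}}$, so that $\|g_v\|_{\ell^2}\le1$ and $\|g_v\|_{\ell^1}^2\le2^{\mathsf h}$. With probability at least $\epsilon/4$,
$$P(T,V,R)\le\delta^{-\zeta}\nu'(T)\mu'(V)\sqrt{\mathsf q_T(Z)}\,g_V(R).$$
Sum this over all outcomes and apply Cauchy–Schwarz in $(t,z)$:
$$\delta^{2\zeta}\lesssim\sum_t\nu'(t)\Big\|\sum_v\mu'(v)\,g_v(\cdot-\lfloor tw(v)\rfloor_\delta)\Big\|_{\ell^2}^2.$$

Take a Schwartz function $\Phi\ge1_{[-1,1]^m}$ with Fourier support in the unit ball. Set $G_v=\delta^{-m/2}\sum_xg_v(x)\Phi((\cdot-x)/\delta)$. Then $\|G_v\|_2\lesssim1$ and $\|\hat G_v\|_\infty^2\lesssim\delta^m2^{\mathsf h}$. The last $\ell^2$ norm is at most the $L^2$ norm of $\sum_v\mu'(v)G_v(\cdot-tw(v))$. Plancherel's theorem and $2|\hat G_v\hat G_{v'}|\le|\hat G_v|^2+|\hat G_{v'}|^2$ then give a $v$ such that
$$\delta^{2\zeta}\lesssim\int|\hat G_v(\xi)|^2\,\Gamma(\xi)\,d\xi,\qquad\Gamma(\xi)=\int\big|\widehat{\nu'}\big(\xi\cdot(w(v)-w(v'))\big)\big|\,d\mu'(v').$$
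Thus $\Xi=\{|\xi|\le1/\delta:\Gamma(\xi)>\delta^{3\zeta}\}$ satisfies
$$2^{\mathsf h}\gtrsim\delta^{2\zeta-m}/|\Xi|.\tag{4}$$
We bound $|\Xi|$ using Lemma 5 with $\theta=\delta^{4\zeta}$. The constants $C$ below do not depend on $\zeta$, which is chosen last.

(i) The $v'$ with $|v-v'|\le\delta^\epsilon$ have $\mu'$-mass $O(\delta^{\epsilon^2-\zeta})\le\theta$. For any other $v'$, the set of $|\xi|\le1/\delta$ with $|\widehat{\nu'}(\xi(v-v'))|\ge\theta$ has measure $\lesssim\delta^{-1+s/\gamma-2\epsilon-C\zeta}$. Each $\xi\in\Xi$ lies in this set for a set of $v'$ of mass at least $\theta$. By Fubini, $|\Xi|\le\delta^{-1+s/\gamma-3\epsilon}$. Now (4) proves (i).

(ii) Let $\Lambda=|\xi|\in[\delta^{-\epsilon},\delta^{-1}]$ and $F(v')=\xi\cdot(w(v)-w(v'))$. Then $|F|\lesssim\Lambda$, and either $|F'|\gtrsim\Lambda$ or $|F''|\gtrsim\Lambda$ throughout $[0,1]$. So $|F'|\ge\Lambda^{1-\epsilon/4}$ outside one interval of length $O(\Lambda^{-\epsilon/4})$. Outside that interval, the preimage of a unit interval has $\mu'$-mass $\lesssim\delta^{-\zeta}\Lambda^{-b+\epsilon/4}$. Lemma 5, with $\epsilon/4$ in place of $\epsilon$, gives
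$$\Gamma(\xi)\lesssim\theta+\delta^{-\zeta}\Lambda^{-\epsilon^2/4}+\delta^{-C\zeta}\Lambda^{1+\epsilon/2-s/\gamma-b}\lesssim\theta .$$
Hence $\Xi\subset B(0,\delta^{-\epsilon})$, and (4) proves (ii). ∎

## 3. Light rays

In Sections 3 and 4 we put $q=1+\gamma$, and $E\subset[0,1)$ is a $(C_0,\gamma)$-set. All sets, measures and functions depend on $n$, which tends to infinity along a sequence. The numbers $C_0$ and $\gamma$ are fixed.

We write $A\lessapprox B$ for $A\le\lambda^{o(1)}B$. In proving such a bound we may pass to subsequences. A bound that holds for all sequences of data is uniform in the data.

### 3.1 Cells

Put $\rho_a=2^{-\lfloor an\rfloor}\sim\lambda^{-a}$ and $[x]_a=\lfloor x\rfloor_{\rho_a}$. For $0\le\omega<1/2$ let
$$\varphi(\omega)=\sqrt{1-\omega^2},\qquad v(\omega)=(\omega,\varphi(\omega)),\qquad S_\omega z=(z_1,\ z_2-\varphi'(\omega)z_1).$$
A *ray* with direction $\omega$ is a map $\ell(t)=z+tv(\omega)$.

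Let $a,j\ge0$ and $0\le k\le a+2j$. A *cell of type $(a,j,k)$* is a triple $Q=(I,J,B)$ of the following form.

- $I$ is a dyadic interval of length $\rho_a$ **that meets $E$**. Its left endpoint is $t_Q$.
- $J$ is a dyadic interval of length $\rho_j$. Its left endpoint is $\omega_Q$.
- $B$ is a parallelogram such that $S_{\omega_Q}B$ is a dyadic $\rho_a\rho_j\times\rho_k$ rectangle.

Cells with $k=a+2j$ are called *curved*, of type $(a,j)$. When $k$ is held fixed as $(a,j)$ varies, we call the cells *flat*.

For $L\ge1$, let $LQ$ be the set of pairs $(t,\ell)$ with $t\in I$, $\omega\in LJ$ and $\ell(t_Q)\in LB$. Here $LJ$ and $LB$ are concentric dilates. For $L=1$, the cells of one type partition the pairs with $t\in E$.

Two cells are *$L$-related* if $LQ\cap LQ'\ne\emptyset$. The type $(a',j',k')$ is *finer* than $(a,j,k)$ if $j'\ge j$, $a'+j'\ge a+j$ and $k'\ge k$.

**Lemma 7.** *Let $L\ge2$, and let $Q,Q'$ have types $(a,j,k)$ and $(a',j',k')$.*

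(a) *If $Q'$ is finer than $Q=(I,J,B)$ and $L$-related to it, then every pair in $LQ'$ with $t\in I$ lies in $L^CQ$.*

(b) *Given $Q'$, $I$ and $J$, at most $L^C\lambda^{(a+j-a'-j')_++(k-k')_+}$ cells $Q=(I,J,B)$ are $L$-related to $Q'$.*

*Proof.* If $\omega,\omega_0,\omega_1$ are within $O(L\rho_j)$ of each other, Taylor's theorem gives
$$S_{\omega_1}(v(\omega)-v(\omega_0))=\big(O(L\rho_j),O(L^2\rho_j^2)\big),\qquad(S_{\omega_1}-S_{\omega_0})z=\big(0,O(L\rho_j|z_1|)\big).$$
Also $\rho_a\rho_j^2\lesssim\rho_k$. Suppose $(t,\ell_0)\in LQ$, where $\ell_0$ has direction $\omega_0$. Then, up to replacing $L$ by $L^C$, the condition $(t,\ell)\in LQ$ is equivalent to
$$|\omega-\omega_0|\le L\rho_j,\quad|y_1|\le L\rho_a\rho_j,\quad|y_2|\le L\rho_k,\qquad\text{where }y=S_{\omega_0}(\ell(t)-\ell_0(t)).$$
Applying this to both cells, with $(t,\ell_0)\in LQ\cap LQ'$, proves (a).

For (b), fix such a pair $(t,\ell_0)$ for one of the cells to be counted. For each of the others choose $\ell$ with $(t,\ell)\in LQ\cap LQ'$. The point $y$ lies in an $L^C\rho_{a'}\rho_{j'}\times L^C\rho_{k'}$ rectangle. Knowing $y$ to precision $\rho_a\rho_j\times\rho_k$ leaves $L^C$ choices for $B$. ∎

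### 3.2 Entropy of random rays

Let $(t,\ell)$ be a random pair with $t\in E$, taking $\lambda^{O(1)}$ values. Let $Q(a,j,k)$ be the cell of that type which contains it. Lemma 7(b) gives
$$H\big(Q(a,j,k)\,\big|\,Q(a',j',k'),[t]_a,[\omega]_j\big)\le n(a+j-a'-j')_++n(k-k')_++O(1).\tag{5}$$

A *standard variable* is a tuple of at most three of $\ell$, $[t]_a$, $[\omega]_j$, $Q(a,j,k)$, with parameters in a bounded range. Let $\iota(W)$ be minus the logarithm of the probability of the value taken by $W$. Call the random pair *regular* if, for every standard $W$, $\iota(W)/n$ converges in $L^1$ to a constant $h(W)$.

Then $h(W)=\lim H(W)/n$, and $h(W|W')$ is defined in the same way. By (5) these limits are Lipschitz in the parameters. Also $h(Q(a,j,k)|Q(a',j',k'))=0$ if $a\le a'$, $j\le j'$ and $k\le k'$.

**Regularisation.** *Every random pair becomes regular after passing to a subsequence and conditioning on an event of probability $\lambda^{-o(1)}$.*

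To see this, discard the outcomes of probability below $\lambda^{-C}$. Consider the $(\log n)^{O(1)}$ standard variables with parameters in a grid of mesh $1/\log n$. Condition on the most likely value $(\theta_W)$ of the vector $(\lfloor\iota(W)\rfloor)$. Afterwards each such $W$ takes at most $2^{\theta_W+1}$ values, each with probability at most $2^{-\theta_W+o(n)}$. Thus $\mathbb E|\iota(W)-H(W)|=o(n)$. This extends to all parameters by (5) and the inequality $\mathbb E|\iota(W)-\iota(W')|\le H(W|W')+H(W'|W)$. The Arzelà–Ascoli argument gives a subsequence along which the limits exist.

For a regular pair put $\sigma(a)=h([t]_a|\ell)$. Then $0\le\sigma'\le\gamma$ almost everywhere, because $E$ is a $(C_0,\gamma)$-set.

Fix $a_0,j_0$ and $0<2u<\tau\le a_0$. Let $Q(a,j)$ denote either the curved cell, or the flat cell with a fixed $k\le a_0-\tau+2j_0$. Define
$$b(j)=h\big([\omega]_j\,\big|\,Q(a_0,j_0)\big),$$
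$$s_r(a,j)=\tfrac1r\,h\big([t]_{a+r}\,\big|\,Q(a,j)\big),\qquad z_r(a,j)=\tfrac1r\,h\big(Q(a+r,j)\,\big|\,Q(a,j),[t]_{a+r}\big).$$
We have $0\le s_r\le\gamma$ and $0\le z_r\le2$. Since $Q(a,j)$ is a function of $([t]_a,\ell)$,
$$h(Q(a+r,j))-h(Q(a,j))=r(s_r+z_r),\qquad rs_r\ge\sigma(a+r)-\sigma(a).\tag{6}$$

**Proposition 8.** *For almost every $(a,j)\in[a_0-\tau,a_0-2u]\times[j_0,j_0+u]$, the following hold as $r\to0$ through powers of 2.*

(i) *For flat cells: if $b'(j)>0$, then $\liminf(\gamma z_r-s_r)\ge0$.*

(ii) *For curved cells: if $b'(j)+\sigma'(a)/\gamma>1$, then $z_r\to2$.*

*Proof.* **Independence.** Put
$$\begin{aligned}\Delta_r(a,j)={}&\big[h([\omega]_{j+r}|Q(a,j))-h([\omega]_{j+r}|Q(a+r,j))\big]\\&+\big[h([t]_{a+r}|Q(a,j))-h([t]_{a+r}|Q(a,j+r))\big].\end{aligned}$$
The function $a\mapsto h([\omega]_{j+r}|Q(a,j))$ is nonincreasing with values in $[0,r]$. So the first bracket is nonnegative, and its integral in $a$ is at most $r^2$. The same holds for the second bracket, integrated in $j$.

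Hence $\sum_r\iint\Delta_r/r<\infty$, and $\Delta_r/r\to0$ almost everywhere. Fix such a point $(a,j)$, with $j>0$, at which $b'(j)$ and $\sigma'(a)$ exist.

**Rescaling.** Let $Q=Q(a,j)=(I,J,B)$, $\delta=\rho_r$ and $\mathcal D=\operatorname{diag}(\rho_a\rho_j,\rho_k)^{-1}S_{\omega_Q}$. Choose $x_Q$ with $\mathcal D(B-x_Q)=[0,1)^2$. Put
$$T=\frac{[t]_{a+r}-t_Q}{\rho_a},\qquad V=\frac{[\omega]_{j+r}-\omega_Q}{\rho_j},\qquad R=\lfloor\mathcal D(\ell(t_Q)-x_Q)\rfloor_\delta,$$
$$w(x)=\rho_a\mathcal D\big(v(\omega_Q+\rho_jx)-v(\omega_Q)\big).$$
In the flat case keep only the first coordinates of $R$ and $w$. Conditionally on $Q$, these objects have the form required in Lemma 6, with $C_0$ enlarged by a constant factor.

Up to an error $O(\delta)$, the variable $Z=R+\lfloor Tw(V)\rfloor_\delta$ equals
$$\mathcal D\big(\ell([t]_{a+r})-x_Q-\rho_aTv(\omega_Q)\big).$$
In the flat case it equals the first coordinate of this vector, and the second coordinate is $O(1)$. So $(Q,T,Z)$ and $Q(a+r,j)$ determine each other up to $O(1)$ choices. Also $Q(a,j+r)$ determines $(Q,V,R)$ up to $O(1)$ choices, by the formula for $S_{\omega_1}-S_{\omega_0}$ in Lemma 7. Therefore
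$$I(V;T,Z|Q)+I(T;V,R|Q)\le(\Delta_r/r+o(1))|\log\delta|,\qquad H(Z|T,Q)=(z_r+o(1))|\log\delta|.$$

**Spread.** We have $a+j\le a_0+j_0$ and $a+2j\le a_0+2j_0$. So (5) gives $h(Q|Q(a_0,j_0),[\omega]_j)=0$. Together with (6), this yields, uniformly in $0\le y\le r$,
$$h([\omega]_{j+y}|Q)\ge b(j+y)-b(j)\ge b'(j)y-o(r),\qquad h([t]_{a+y}|Q)\ge\sigma'(a)y-o(r).$$
In both cases of the proposition $b'(j)>0$, since $\sigma'\le\gamma$. Take a small $\epsilon>0$, then $\zeta$ from Lemma 6, then a small $r$, and let $n\to\infty$.

Apply regularity at the finitely many $y\in\frac{\zeta r}4\mathbb Z\cap[0,r]$ and at $y=r$. It shows that, for values of $Q$ of total probability $1-o(1)$, the following hold conditionally on $Q$:

- $V$ is $b'(j)$-spread on $[\delta,1]$;
- $T$ is $\sigma'(a)$-spread on $[\delta,1]$, and $s_r$-spread on $\{\delta\}$.

By Markov's inequality, (3) holds conditionally on $Q$ outside probability $\Delta_r/(r\zeta^2)+o(1)$. Apply Lemma 6 and average over $Q$. For all small $r$ this gives $z_r\ge s_r/\gamma-6\epsilon$ in case (i), and $z_r\ge2-6\epsilon$ in case (ii). ∎

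### 3.3 An inequality for light rays

Let $m$ be a measure on rays. For $Q=(I,J,B)$, let $m(Q)$ be the mass of the rays with $\omega\in J$ and $\ell(t_Q)\in B$. Summing over curved cells of type $(a,j)$, put
$$\Psi_m(a,j)=\lambda^{\gamma(a+3j)}\sum_Qm(Q)^q.$$

**Proposition 9.** *If $m$ consists of $\lambda^{O(1)}$ atoms and $0<\tau\le a_1$, then*
$$\Psi_m(a_1,j_1)\lessapprox\max_{0\le y\le\tau}\Psi_m(a_1-\tau,j_1+y).$$

*Proof.* Choose one point of $E$ in each dyadic $\rho_{a_1}$-interval that meets $E$. For these times $t$, give $(t,\ell)$ the probability $m(\ell)m(Q_1)^\gamma/\Sigma$. Here $Q_1=Q(a_1,j_1)$, and $\Sigma=\sum m(Q)^q$ over the cells of this type. Now regularise. The new law satisfies
$$H(t,\ell)\ge\log\Sigma-\mathbb E\log m(\ell)-\gamma\,\mathbb E\log m(Q_1)-o(n),$$
while Gibbs' inequality gives $H(Q_1)\le\log\Sigma-q\,\mathbb E\log m(Q_1)$. Thus
$$\log\Sigma\le qH(t,\ell)-\gamma H(Q_1)+q\,\mathbb E\log m(\ell)+o(n).$$
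For any curved type $(a,j)$, two applications of Gibbs' inequality give
$$\begin{aligned}\log\sum m(Q)^q&\ge H(Q(a,j))+qH(\ell|Q(a,j))+q\,\mathbb E\log m(\ell)\\&=qH([t]_a,\ell)-\gamma H(Q(a,j))+q\,\mathbb E\log m(\ell).\end{aligned}$$
Define the Lipschitz functions
$$G(a,j)=q\sigma(a)-\gamma h(Q(a,j))+\gamma(a+3j),\qquad g(a)=\max_{j_1\le j\le j_1+a_1-a}G(a,j).$$
By the last two inequalities, it suffices to show that $g$ is nonincreasing on $[a_1-\tau,a_1]$.

Suppose not. Then $g'(a_0)=3c>0$ at some interior Lebesgue point $a_0$ of $\sigma'$. Put $s=\sigma'(a_0)$, and let $j_0$ attain the maximum defining $g(a_0)$. For small $y>0$,
$$G(a_0-y,j)\le G(a_0,j_0)-2cy\qquad(j_0\le j\le j_0+y).\tag{7}$$

Let $Q'=Q(a_0-u,j_0+u)$. By (5) and (6),
$$h(Q')+\sigma(a_0)-\sigma(a_0-u)\le h(Q',[t]_{a_0})\le h(Q(a_0,j_0))+b(j_0+u)+u.$$
Consequently
$$G(a_0,j_0)-G(a_0-u,j_0+u)\le\gamma\, b(j_0+u)+\sigma(a_0)-\sigma(a_0-u)-\gamma u.$$
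Compare this with (7). For every small $u$, we get $\gamma b'(j)+s>\gamma+c$ on a subset of $[j_0,j_0+u]$ of positive measure.

Take $u=y^2$. Choose $j$ in this subset such that Proposition 8(ii) holds for almost every $a\in[a_0-y,a_0-2u]$. By (6) and $\sigma'\le\gamma$,
$$G(a+r,j)-G(a,j)\le\gamma r(2-z_r).$$
So $\partial_aG(a,j)\le0$ for almost every $a$ in this interval with $\sigma'(a)>s-c$. The remaining $a$ have measure $o(y)$. Since $G$ is Lipschitz, $G(a_0,j_0)\le G(a_0-y,j)+o(y)$. This contradicts (7). ∎

## 4. Proof of Theorem 1

### 4.1 Reductions

After a dilation, $E\subset[0,1)$. For these times the kernel of $U(t)P_n$ is $O((\lambda|x|)^{-N})$ when $|x|\ge2$. So it suffices to treat data $f_0$ supported in the unit disc, with $\|f_0\|_p=1$.

Fix $0<\eta<1$. Split $P_nf_0$ smoothly into $O(\lambda^{2\eta})$ pieces $f$, each with Fourier support in a disc of radius $\lambda^{1-\eta}$. Each piece satisfies $\|f\|_2+\|f\|_p\lesssim1$, and $f(x)=O((\lambda|x|)^{-N})$ for $|x|\ge2$. Since $\eta$ is arbitrary, it is enough to prove
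$$\sum_{t\in E}\|U(t)f\|_p^p\lessapprox\lambda^\gamma.\tag{8}$$

After a rotation, there is a fixed $\chi\in C_c^\infty(\mathbb R^2\setminus0)$ with $0\le\chi\le1$ and $\chi(D/\lambda)f=f$. We arrange that $-\xi/|\xi|=v(\omega(\xi))$ with $\omega(\xi)\in[\frac18,\frac14]$ on its support. Take a smooth $\chi_0\ge0$ supported in $[-0.1,1.1]$ with $\sum_{i\in\mathbb Z}\chi_0(\cdot-i)^2=1$.

From now on all energies refer to cells with $a+2j\le1$. For $Q=(I,J,B)$ define
$$\chi_J(\xi)=\chi(\xi/\lambda)\,\chi_0\Big(\frac{\omega(\xi)-\omega_Q}{\rho_j}\Big),\qquad\Pi_Q=1_B\,\chi_J(D)U(t_Q),\qquad e(Q)=\|\Pi_Qf\|_2^2.$$
Summing over the cells with a given type and a given time interval,
$$\sum_Q\Pi_Q^*\Pi_Q=\chi(D/\lambda)^2.\tag{9}$$

We call errors of size $O(\lambda^{-N})$, with $N$ as large as we wish, *negligible*, and we omit them. The cells with $B\cap B(0,10)=\emptyset$ have negligible total energy. Hence only $\lambda^{O(1)}$ cells matter.

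### 4.2 Transport of energy

Let $|s|\le\rho_a$ and $y=S_{\omega_Q}(x-sv(\omega_Q))$. The kernel of $\chi_J(D)U(s)$ at $x$ is
$$O_N\Big(\lambda^2\rho_j\Big(1+\frac{|y_1|}{\rho_a\rho_j}+\frac{|y_2|}{\rho_a\rho_j^2}\Big)^{-N}\Big).\tag{10}$$
To prove this, substitute $\xi=S_{\omega_Q}^{\mathsf T}(\lambda\rho_j\zeta_1,\lambda\zeta_2)$. The amplitude becomes a bump function. The phase becomes $\lambda\rho_jy_1\zeta_1+\lambda y_2\zeta_2$ plus a function all of whose derivatives are $O(\lambda\rho_a\rho_j^2)$. Since $\lambda\rho_a\rho_j^2\ge1$, integration by parts gives (10).

Let $Q,Q'$ be cells whose time intervals share a point $t$. Then
$$\Pi_Q\Pi_{Q'}^*=\big[1_B\chi_J(D)U(t_Q-t)\big]\big[U(t-t_{Q'})\chi_{J'}(D)1_{B'}\big].$$
This vanishes unless the supports of $\chi_J$ and $\chi_{J'}$ share a direction $\omega$. By (10), an intermediate point $z$ contributes negligibly unless the ray with direction $\omega$ and $\ell(t)=z$ satisfies $(t,\ell)\in LQ\cap LQ'$. Here $L$ may be any fixed positive power of $\lambda$.

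So there is $L=\lambda^{o(1)}$ such that $\Pi_Q\Pi_{Q'}^*$ is negligible unless $Q,Q'$ are $L$-related. We write $Q\sim Q'$ for this relation. We allow $L$ to be replaced by $L^C$ a number of times that is independent of $n$.

Let $e^*(Q)$ be the sum of $e(\tilde Q)$ over the cells $\tilde Q\sim Q$ of the same type. By Lemma 7(b), $\sum e^*(Q)^q\lessapprox\sum e(Q)^q$ for each type.

**Lemma 10.** *Let $\mathcal F$ be a family of cells with one type and one time interval $I$.*

(a) *Fix another type, and a time interval of that type meeting $I$. Let $\mathcal F'$ consist of the cells with this type and interval that are related to some member of $\mathcal F$. Then $\sum_{\mathcal F}e\lesssim\sum_{\mathcal F'}e$.*

(b) *If all members of $\mathcal F$ are finer than $Q$ and related to $Q$, then $\sum_{\mathcal F}e^*\lessapprox e^*(Q)$, with a larger $L$ on the right.*

*Proof.* By (9), $f=\sum\Pi_{Q'}^*\Pi_{Q'}f$, summed over the second type and interval. Let $f_1$ be the part of this sum over $\mathcal F'$. For $Q\in\mathcal F$, the function $\Pi_Q(f-f_1)$ is negligible. By (9) again,
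$$\sum_{\mathcal F}\|\Pi_Qf_1\|_2^2\le\|f_1\|_2^2\le\sum_{\mathcal F'}e.$$
This proves (a).

For (b), apply (a) to the family of all cells that occur in the sums $e^*$ on the left, using the type and interval of $Q$. Each such cell occurs $\lessapprox1$ times. By Lemma 7(a), every member of the resulting $\mathcal F'$ is related to $Q$. ∎

Summing over curved cells of type $(a,j)$, define
$$\Psi(a,j)=\lambda^{\gamma(a+3j)}\sum_Qe(Q)^q.$$
By Lemmas 10(a) and 7(b), moving $(a,j)$ a distance $y$ changes $1+\Psi$ by a factor at most $\lambda^{Cy+o(1)}$. So along a subsequence, $\frac1n\log(1+\Psi)$ converges uniformly to a Lipschitz function $\psi\ge0$ on the triangle $a,j\ge0$, $a+2j\le1$. Put $M(a)=\max_j\psi(a,j)$, which is also Lipschitz.

**The end $a=1$.** Here $j=0$, and the sets $B$ are squares of side $1/\lambda$. By (10),
$$\sum_{t\in E}\|U(t)f\|_p^p\lesssim\lambda^{2\gamma}\sum_Qe(Q)^q=\lambda^\gamma\Psi(1,0).$$

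**The end $a=0$.** Hölder's inequality gives $\Psi(0,j)\lesssim\sum_J\|\chi_J(D)f\|_p^p$. Córdoba [C] proved that the Fourier projections $\mathsf S_i$ to $N\ge2$ equal sectors of the plane satisfy
$$\Big\|\Big(\sum_i|\mathsf S_if|^2\Big)^{1/2}\Big\|_4\lesssim(\log N)^C\|f\|_4.$$
Each $\chi_J$ is supported in $O(1)$ sectors of angle $\sim\rho_j$, and its kernel has $L^1$ norm $O(1)$. Interpolating with $L^2$ gives $\sum_J\|\chi_J(D)f\|_p^p\lessapprox1$, because $2\le p\le4$. Thus $M(0)=0$.

It remains to prove that $M$ is nonincreasing, since this gives $\psi(1,0)=0$ and hence (8).

Suppose it is not. Then $M'(a_0)>0$ for some $0<a_0<1$. Choose $j_0$ with $\psi_0:=\psi(a_0,j_0)=M(a_0)$. There are $c>0$ and $0<\tau\le\min(a_0,\eta)$ such that
$$M(a_0-y)\le\psi_0-cy\qquad(0\le y\le\tau).\tag{11}$$
In particular $\psi_0>0$. We derive a contradiction in each of two cases.

### 4.3 The case $a_0+2j_0<1$

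Decrease $\tau$ so that $a_0+2j_0+\tau\le1$. For each time interval $I$ of length $\rho_{a_0-\tau}$, let
$$m_I=\sum_{Q'}e(Q')\,\delta_{\ell_{Q'}}.$$
The sum runs over the non-negligible curved cells $Q'$ of type $(a_0-\tau,j_0+\tau)$ with interval $I$, and $\ell_{Q'}$ is any ray of $Q'$. This type is finer than $(a_0,j_0)$, and finer than $(a_0-\tau,j_0+y)$ for $0\le y\le\tau$.

If $Q$ has type $(a_0,j_0)$ and its interval lies in $I$, then Lemmas 10(a) and 7(a) give
$$e(Q)\lesssim\sum_{\tilde Q\sim Q}m_I(\tilde Q),$$
where $\tilde Q$ has the type of $Q$. If $Q$ has type $(a_0-\tau,j_0+y)$ and interval $I$, then Lemma 10(b) gives $m_I(Q)\lessapprox e^*(Q)$.

Apply Proposition 9 to $m_I$ and $E\cap I$, and sum over $I$. Only $O(n)$ distinct partitions occur as $y$ varies. We obtain $\psi_0\le M(a_0-\tau)$, which contradicts (11).

### 4.4 The case $a_0+2j_0=1$

Here the cells are single wave packets, and interference matters. We use flat cells with $k=1-\eta$.

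**Step 1: passing to flat cells.** For $k\le a+2j\le1$ we claim that
$$\Psi(a,j)\sim\lambda^{\gamma(j+k)}\sum_{Q^\flat\text{ of type }(a,j,k)}e(Q^\flat)^q.\tag{12}$$
A flat cell $Q^\flat$ is a union of $K\sim\lambda^{a+2j-k}$ curved cells $Q$. So Hölder's inequality gives $\gtrsim$.

Conversely, $F=\chi_J(D)U(t_Q)f$ has Fourier support in a disc of radius $\lambda^k$. Hence $|F|^2$ is dominated by a constant times its convolution in $z_2$ with $\lambda^k(1+\lambda^k|z_2|)^{-2}$. This gives
$$e(Q)\lesssim K^{-1}\sum_{i\in\mathbb Z}(1+|i|)^{-2}\,e\big(Q^\flat+(0,i\rho_k)\big),$$
and (12) follows. All cells below are flat.

**Step 2: many directions must interfere.** Fix $u>0$ much smaller than both $\tau$ and $c\tau$. By dyadic pigeonholing there is a family $\mathcal F$ of cells of type $(a_0,j_0)$, all with $e(Q)\sim e_0$, such that
$$\lambda^{\gamma(j_0+k)}|\mathcal F|\,e_0^q=\lambda^{\psi_0+o(1)}.\tag{13}$$
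In particular $e_0\ge\lambda^{-O(1)}$.

Let $Q'$ denote cells of type $(a_0-2u,j_0+u)$. The parallelogram of $Q$ lies in a vertical strip of width $\sim\lambda^{-a_0-j_0}$. In the coordinates $S_{\omega_{Q'}}z$, functions in the range of $\chi_{J'}(D)$ have bandwidth $O(\lambda^{1-j_0-u})$ in the first variable. The one-dimensional Bernstein inequality therefore gives $\|\Pi_Q\Pi_{Q'}^*\|\lesssim\lambda^{-u/2}$. By (9),
$$e(Q)^{1/2}\lesssim\lambda^{-u/2}\sum_{Q'\sim Q}e(Q')^{1/2}.$$

By Lemma 7(b), this sum has $\lessapprox1$ terms for each direction interval $J'$. Pigeonhole again, keeping (13). We obtain an integer $\mathcal M\lessapprox\lambda^u$ and a number $e_1$ with
$$e_1\gtrapprox\lambda^u\mathcal M^{-2}e_0,$$
such that each $Q\in\mathcal F$ is related to $\mathcal M$ selected cells $Q'$ with distinct $J'$ and $e(Q')\ge e_1$.

Each $Q'$ is related to $\lessapprox\lambda^{2u\gamma+u}$ cells $Q$, by the Assouad condition and Lemma 7(b). So (12) and (13) give
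$$\Psi(a_0-2u,j_0+u)\gtrapprox\lambda^{\gamma(j_0+u+k)}\,|\mathcal F|\,\lambda^{-2u\gamma-u}\,e_1^q\gtrapprox\lambda^{\psi_0}\mathcal M^{-2q}.$$
Since $q\le2$, (11) forces $\mathcal M\gtrapprox\lambda^{cu/2}$.

**Step 3: a random ray.** Choose $(Q,Q')$ uniformly among the $|\mathcal F|\mathcal M$ selected pairs. Assign to it a pair $(t,\ell)\in LQ\cap LQ'$ with $t\in E$, and regularise. Then
$$H(Q)=\log|\mathcal F|+o(n),\qquad H(Q'|Q)=\log\mathcal M+o(n).$$
The cells $Q$ and $Q(a_0,j_0)$ determine each other up to $\lambda^{o(1)}$ choices, and so do $J'$ and $[\omega]_{j_0+u}$. Hence $b(j_0+u)\ge cu/2>0=b(j_0)$.

We can therefore choose $j\in[j_0,j_0+u]$ with $b'(j)>0$ such that Proposition 8(i) holds for almost every $a$. By bounded convergence there is $0<r\le u$ with
$$\int_{a_0-\tau}^{a_0-2u}(s_r-\gamma z_r)_+(a,j)\,da\le u.$$
Average over translates of a progression of step $r$. This gives points $a_i=a_1-(i-1)r$, $1\le i\le i_*$, with $a_1\in[a_0-3u,a_0-2u]$ and $a_{i_*}\in[a_0-\tau,a_0-\tau+u]$, such that
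$$\sum_ir\,(s_r-\gamma z_r)_+(a_i,j)\le u.\tag{14}$$

**Step 4: following the energy.** Put
$$Q_i=Q(a_i,j),\qquad\Lambda_i=H(Q_i)+q\,\mathbb E\log e^*(Q_i).$$
The cell $Q'$ is finer than each $Q_i$ and related to it. So $e^*(Q_i)\gtrapprox e_1\gtrapprox\lambda^{-u}e_0$, and negligible errors are harmless. By (5), $H(Q_1)\ge\log|\mathcal F|-O(un)$. Thus
$$\Lambda_1\ge\log(|\mathcal F|e_0^q)-O(un),$$
with an absolute implied constant.

Given $Q_{i+1}$ and $[t]_{a_i}$, the possible values of $Q_i$ have the same time interval. They are finer than $Q_{i+1}$ and related to it. Lemma 10(b) and Gibbs' inequality give
$$\mathbb E\log e^*(Q_{i+1})\ge\mathbb E\log e^*(Q_i)+nr\,z_r(a_{i+1},j)-o(n).$$
Together with (6), this yields
$$\Lambda_{i+1}\ge\Lambda_i+nr\,(\gamma z_r-s_r)(a_{i+1},j)-o(n).$$

Sum over $i$ and use (14). By Gibbs' inequality, $\Lambda_{i_*}\le\log\sum e^*(Q)^q$, summed over the cells of type $(a_{i_*},j)$. So (12) and (13) give
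$$\psi(a_{i_*},j)\ge\psi_0-O(u).$$
But (11) gives $\psi(a_{i_*},j)\le\psi_0-c(\tau-u)$. For small $u$ this is a contradiction. Theorem 1 is proved. ∎

## 5. Consequences

### Proof of Corollary 2

(a) The set $E$ is a $(C_0,\gamma')$-set for every $\gamma'>\gamma$, and for $\gamma'=1$. Interpolate Theorem 1 with the $L^2$ bound and with the standard bound $\|U(t)P_n\|_{L^\infty\to L^\infty}\lesssim\lambda^{1/2}$. This gives the stated upper bound with $\gamma'$ in place of $\gamma$. Let $\gamma'\to\gamma$. The lower bound is the one from [BRRS] quoted in the introduction.

(b) The support of $\mu$ is a $(C_0,\beta)$-set, and each dyadic $\lambda^{-1}$-interval has mass $O(\lambda^{-\beta})$. In each such interval that meets the support, choose a point of the support that nearly maximises $\|U(t)P_nf\|_p$. These points form two $\lambda^{-1}$-separated sets. Theorem 1 gives the case $p=2+2\beta$, and interpolation with $L^2$ gives the rest. ∎

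### Proof of Theorem 4

**Sufficiency.** We follow the reduction in [W]. If $p>1+\beta$, the conditions hold for $r=p$. So we may assume $r\le p$.

Let $t_I$ be the left endpoints of the dyadic $\lambda^{-1}$-intervals that meet $E$. There are $O(\lambda^{\beta+\epsilon})$ of them. For $F\in C^1$,
$$V^r_EF\lesssim\|F(t_I)\|_{\ell^r_I}+\int_0^{1/\lambda}\|F'(t_I+y)\|_{\ell^r_I}\,dy.$$
Apply this to $F(t)=A_tP_nf(x)$. By Hölder's inequality, passing from $\ell^r$ to $\ell^p$ costs a factor $\lambda^{(\beta+\epsilon)(1/r-1/p)}$.

By stationary phase, $A_tP_n$ and $\lambda^{-1}\partial_tA_tP_n$ have the form $\lambda^{-1/2}\sum_\pm m_\pm(t,D)U(\pm t)P_n$, where the multipliers have uniformly integrable kernels. For $p\ge2$, the proof of Corollary 2(a) applies uniformly to the sets $\{t_I+y\}$. For $p\le2$, both operators have $L^p$ norm $O(\lambda^{-(1-1/p)})$, by interpolation between $L^1$ and $L^2$. Altogether,
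$$\|V^r_EAP_nf\|_p\lesssim\lambda^{\beta/r-\min\{1-1/p,\ 1/2,\ (1+\beta)/p\}+O(\epsilon)}\|f\|_p.$$
This is summable in $n$. The low-frequency part is dominated by convolution with an integrable function.

**Necessity.** For a sequence of $\lambda$, the set $E$ contains $10/\lambda$-separated points $t_1<\dots<t_K$ with $K=\lambda^{\beta+o(1)}$.

For $f=1_{B(0,1/\lambda)}$, the variation is $\gtrsim1/\lambda$ on a set of measure $\gtrsim K/\lambda$. This forces $p\ge1+\beta$.

Next let $f=\sum_S\pm1_S$ with independent signs and disjoint sets $S$. Suppose that no $S$ meets two of the circles $|y-x|=t_i$. By Khintchine's inequality,
$$\mathbb E|A_{t_{i+1}}f(x)-A_{t_i}f(x)|\gtrsim\Big(\sum_S(A_{t_i}1_S(x))^2\Big)^{1/2}.$$
If the right side is $\gtrsim\mathsf a$ for all $i$ and all $x\in\Omega$, then boundedness implies $\mathsf aK^{1/r}|\Omega|^{1/p}\lesssim\|f\|_p$. Three choices give the remaining conditions. The last is Wheeler's example.

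| Sets $S$ | $\Omega$ | $\mathsf a$ | Condition |
|---|---|---|---|
| $\lambda^{-1}$-squares tiling $[-3,3]\times[0,\lambda^{-1}]$ | $B(0,\frac12)$ | $\lambda^{-1}$ | $\beta/r\le1-1/p$ |
| $\lambda^{-1}$-squares tiling $[-3,3]^2$ | $B(0,\frac12)$ | $\lambda^{-1/2}$ | $\beta/r\le1/2$ |
| $\lambda^{-1}$-neighbourhoods of the circles of radius $t_i$ about 0 | $B(0,\lambda^{-1})$ | $1$ | $\beta/r\le(1+\beta)/p$ |

∎

## 6. Proof of Theorem 3

The construction is a many-scale version of the grid example behind the exceptional projections of Kaufman and Mattila [KM].

**The set.** For $m\ge1$ let
$$D=m!,\qquad n_m=(m+1)!,\qquad g=\lfloor(1-\beta/\gamma)D/2\rfloor.$$
Cut the integers in $(n_m,n_{m+1}]$ into blocks $(iD,(i+1)D]$. Delete the first $g$ and the last $g$ integers of each block. Let $\mathcal N$ consist of the remaining integers, over all $m$, that have the form $\lfloor l/\gamma\rfloor$ with $l\in\mathbb N$. Put
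$$E=\Big\{1+\sum_{i\in\mathcal N}\varepsilon_i2^{-i}:\ \varepsilon_i\in\{0,1\}\Big\}.$$

Each block contains $\beta D+O(1)$ elements of $\mathcal N$, and $D/n_m\to0$. So $\mathcal N$ has natural density $\beta$. Hence $E$ has Hausdorff and Minkowski dimension $\beta$, and
$$N(E\cap I,\delta)\le\delta^{-o(1)}(|I|/\delta)^\beta\quad\text{uniformly for }\delta\le|I|\le1.$$
This gives quasi-Assouad dimension $\beta$ and $\nu_E^\sharp(\alpha)=\max(\alpha,\beta)$.

Any $L$ consecutive integers contain at most $\gamma L+O(1)$ elements of $\mathcal N$, and this is attained for arbitrarily large $L$. So $\dim_AE=\gamma$.

**Arithmetic.** Fix a large $m$. Put
$$Q=2^D,\quad N=2^g,\quad K=Q/N,\quad M=\tfrac12(m+1)(m+2),\quad\lambda=2^{n_{m+1}}=Q^{2M},\quad\delta=Q^{-M}.$$
Let $E'\subset E$ consist of the points that use only digits in $(n_m,n_{m+1}]$. It is $\lambda^{-1}$-separated and has $\lambda^{\beta-o(1)}$ points. Each $t\in E'$ has the form
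$$t=1+K^{-1}\sum_{i\ge1}t_iQ^{-i},\qquad t_i\in\mathbb Z,\quad0\le t_i<K/N.$$
With integer digits, define
$$X=\Big\{\sum_{i=1}^Mx_iQ^{-i}:0\le x_i<K\Big\},\qquad Y=\Big\{K\sum_{i=1}^My_iQ^{-i}:0\le y_i<N\Big\}.$$

As $(x,y)$ runs through $X\times Y$, the sum $x+y$ runs through $\delta\mathbb Z\cap[0,1)$ exactly once. In contrast, for $t\in E'$,
$$x+y-ty=x-\sum_{i,l}t_iy_lQ^{-i-l}=\sum_{i\ge1}c_iQ^{-i},\qquad c_i\in\mathbb Z,\quad|c_i|\le MK.$$
All these numbers lie within $2M\delta$ of a set of at most $(3MK)^M$ points. Since $\log M=o(D)$, their $O(\delta)$-neighbourhood has measure at most
$$\lambda^{o(1)}N^{-M}=\lambda^{-\frac14(1-\beta/\gamma)+o(1)}.\tag{15}$$

**The wave.** Write $z=(z',z_d)\in\mathbb R^d$. Take a nonzero Schwartz function $\Phi$ with $\hat\Phi\ge0$ supported in a small ball about 0. For $x\in X^{d-1}$ and $y\in Y^{d-1}$ put
$$\theta_y=\Big(\frac yd,\sqrt{1-\frac{|y|^2}{d^2}}\Big),\qquad f_{x,y}(z)=e^{i\lambda\theta_y\cdot z}\,\Phi\Big(\frac{z'-(x+y)/d}\delta,\ z_d\Big).$$
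Let $f=\sum\pm f_{x,y}$, with independent signs. The points $x+y$ are distinct points of $\delta\mathbb Z^{d-1}\cap[0,1)^{d-1}$. So $\|f\|_p\lesssim1$ for every choice of signs. Also $P_nf=f$ for $n=n_{m+1}$.

On the Fourier support of $f_{x,y}$, the difference $|\xi|-\xi\cdot\theta_y$ is bounded by a small constant, because $\delta^{-2}=\lambda$. Hence, for $t\in[1,2]$,
$$|U(t)f_{x,y}(z)|\gtrsim1\quad\text{whenever}\quad|z'-(x+y-ty)/d|\le\delta,\quad|z_d|\le1.$$

Fix $t\in E'$, and let $\Omega$ be the union of these slabs. There are $\delta^{-(d-1)}$ slabs, each of measure $\sim\delta^{d-1}$. Therefore $\mathbb E\int_\Omega|U(t)f|^2\gtrsim1$. By (15),
$$|\Omega|\le\lambda^{-\frac{d-1}4(1-\beta/\gamma)+o(1)}.$$
Hölder's inequality gives
$$\mathbb E\|U(t)f\|_p^p\gtrsim|\Omega|^{1-p/2}\ge\lambda^{\frac14(1-\beta/\gamma)\alpha-o(1)}.$$
Sum over the $\lambda^{\beta-o(1)}$ times $t\in E'$, and choose signs for which the sum is at least its mean. Since $E'$ extends to a maximal $\lambda^{-1}$-separated subset of $E$, the theorem follows. ∎
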